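\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand\kk{\Bbbk}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\PP{\mathbb{P}}
\newcommand\cO{\mathcal{O}}
\newcommand\fS{\mathfrak{S}}
\newcommand\GL{\mathrm{GL}}
\newcommand\OB{\mathcal{OB}}
\newcommand\sG{\mathsf{G}}
\newcommand\smod{\textup{-smod}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\RInd}{RInd}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
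\numberwithin{equation}{section}
\setenumerate[1]{label=(\alph*)}

\begin{document}

\title[Diagrammatics in large characteristic]{Diagrammatics for general linear supergroups in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the first and second fundamental theorems of invariant theory for every general linear supergroup $\GL(m|n)$ in characteristic $p$, provided $p$ exceeds an explicit bound depending only on $m$ and $n$. We show that the natural functor from the oriented Brauer category to the supercategory of $\GL(m|n)$-supermodules is full, and that its kernel is generated by a single idempotent. In particular, the symmetric group generates the endomorphisms of every tensor power of the natural supermodule, a statement known to fail for small primes. The proof uses filtrations by complexes induced from parabolic subgroups that are chosen adaptively.
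\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A description of a category of representations by string diagrams consists of two statements:
\begin{enumerate}
    \item \emph{The first fundamental theorem.} Every equivariant map between tensor products of the chosen modules is a linear combination of diagrams.
    \item \emph{The second fundamental theorem.} Every relation among these diagrams follows from a given list.
\end{enumerate}

The basic example is the general linear supergroup $G=\GL(m|n)$ over a field $\kk$, with its natural supermodule $V=\kk^{m|n}$. The diagrams form the \emph{oriented Brauer category} $\OB_\kk(m-n)$, and there is a monoidal superfunctor
\[
    \sG \colon \OB_\kk(m-n) \to G\smod
\]
taking the generating object to $V$. It is full if and only if the homomorphisms
\begin{equation} \label{Phi}
    \Phi_r \colon \kk\fS_r \to \End_G(V^{\otimes r}), \qquad r \ge 0,
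\end{equation}
given by signed permutation of the tensor factors, are all surjective. In characteristic zero, Sergeev \cite{Ser84} and Berele and Regev \cite{BR87} proved surjectivity and determined the kernel; see \cite{CW12,Cou18} for the categorical formulation. Samchuck-Schnarch and Savage \cite{SS23} defined more general \emph{incarnation superfunctors} over an arbitrary field, and proved fullness for the real forms of the classical supergroups. Since they argue by reduction to the complex numbers, their fullness results are confined to characteristic zero.

In characteristic $p$, the ordinary and super theories part ways. For $n=0$, De Concini and Procesi \cite{DP76} showed that $\Phi_r$ is surjective for every $p$. For supergroups, the problem was taken up by Coulembier, Etingof, Kleshchev, and Ostrik \cite{CEKO23}. They determined when $\Phi_r$ is injective, proved that it is always surjective for $\GL(1|1)$, and discovered that it is \emph{not} surjective in general; we recall an example in Remark~\ref{small}. This leaves open whether, for general $m$ and $n$, there is even one prime for which the first fundamental theorem holds. Reduction from characteristic zero does not decide the matter, because each of the infinitely many degrees $r$ could contribute new bad primes.

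We show that the set of bad primes is finite. Our first main result (Theorem~\ref{FFT}) states that
\[
    \sG \text{ is full whenever } p > 2\binom{m+n}{m}^2.
\]
Thus Schur--Weyl duality holds in all degrees, and the morphism spaces between mixed tensor powers have the same dimensions as in characteristic zero. We also show that there are no nonsplit extensions between mixed tensor powers. Our second main result (Theorem~\ref{SFT}) states that, for $p > 2\binom{m+n+2}{m+1}^2$, the kernel of $\sG$ is generated by the idempotent attached to the rectangular partition with $m+1$ rows and $n+1$ columns. Together, these give a presentation of the supercategory of tensor supermodules by generators and relations. We also deduce fullness of the oriented incarnation superfunctors of \cite{SS23} for central simple algebras in large characteristic (Corollary~\ref{forms}).

For ordinary groups, results of this kind rest on good filtrations, whose factors are induced from one fixed Borel subgroup. We instead filter $V^{\otimes r}$ by complexes induced from many different parabolic subgroups. The technique of changing the Borel subgroup by odd reflections when computing cohomology is due to Penkov \cite{Pen90}, and was extended to positive characteristic by Zubkov \cite{Zub16}; see also \cite{BK03}. Our use of parabolic subgroups with a Levi factor $\GL(k|k)$ acting trivially is inspired by work of Gruson and Serganova \cite{GS10}. The difficulty in characteristic $p$ is that an odd reflection is unavailable whenever a certain hook length is divisible by $p$, which happens again and again as $r$ grows. The new idea is to choose the parabolic subgroup step by step, while the filtration is being built, so that a forbidden reflection is never needed. A counting argument (Lemma~\ref{game}) shows that this can be done forever once $p$ is large in terms of $m$ and $n$.

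\subsection*{Further directions}

We do not claim that our bounds are optimal. The threshold must grow with $m$ and $n$, but the known obstructions are only linear in these parameters, and it would be interesting to know whether a linear bound suffices. One would also like to treat the orthosymplectic supergroups, which correspond to the unoriented supercategories of \cite{SS23}. Our argument uses the fact that tensoring with $V$ only adds boxes to a partition, while tensoring with $V^*$ only removes them, so it does not apply as it stands to a self-dual supermodule. Finally, we expect the method to adapt to quantum general linear supergroups at roots of unity of large order.

\section{The oriented incarnation superfunctor} \label{sec:inc}

In this section, we fix our notation and reduce both fundamental theorems to statements about the maps \eqref{Phi}. Throughout the paper, $\kk$ is a field of characteristic $p>2$, and $G=\GL(m|n)$ is regarded as a group superscheme. The spaces $\Hom$ and $\Ext$ contain elements of both parities, and we do not distinguish between a supermodule and its parity shift.

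The category $\OB_\kk(m-n)$ is the free rigid symmetric $\kk$-linear monoidal category on an object $\uparrow$ of dimension $m-n$; see \cite[\S5, \S6]{SS23} for this category and the superfunctor $\sG$. A morphism space between two words in $\uparrow$ and its dual is either zero or, after bending strands, identified with some $\kk\fS_r$. In the first case, the corresponding morphism space in $G\smod$ vanishes too, as one sees from the action of the scalar matrices. In the second case, $\sG$ is identified with $\Phi_r$. It therefore suffices to study the maps $\Phi_r$ and their kernels $K_r$.

Changing the parity of $V$ interchanges $m$ and $n$, and twists the action of $\fS_r$ by the sign character. So we may, and do, assume that
\[
    \delta := m-n \ge 0.
\]

A partition $\lambda$ is a \emph{hook partition} if $\lambda_{m+1} \le n$. We write $\lambda^t$ for its transpose and $f^\lambda$ for its number of standard tableaux. By \cite{Ser84,BR87}, the map $\Phi_r$ is surjective over $\Q$, and its kernel is the sum of the simple ideals of $\Q\fS_r$ indexed by the partitions that are not hook partitions. Both $\Phi_r$ and the linear equations defining $\End_G(V^{\otimes r})$ are defined over $\Z$, and ranks cannot increase under reduction modulo $p$. Hence
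\begin{equation} \label{semicont}
    \dim_\kk \im \Phi_r \le \sum_{\text{hook } \lambda,\ |\lambda|=r} (f^\lambda)^2 \le \dim_\kk \End_G(V^{\otimes r}).
\end{equation}

\begin{rem} \label{small}
    Here is an instance of the failure found in \cite{CEKO23}. Suppose $n \ge 1$ and $p \le m+1$, and let $r=m+n(p-1)+1$. A tensor product of $r$ basis vectors contains an even vector twice or an odd vector $p$ times, so it is killed by the antisymmetrizer. Since $r<(m+1)(n+1)$, the middle term of \eqref{semicont} is $r!$. Thus $\Phi_r$ is not surjective.
\end{rem}

\section{Parabolic induction} \label{sec:ind}

In this section, we collect the facts about induction that will be needed. By a \emph{parabolic subgroup} we mean the stabilizer of a flag of subspaces, each spanned by standard basis vectors. For parabolic subgroups $Q \subseteq Q^+$, let $\RInd_Q^{Q^+}$ be the right derived functor of induction. We write $\RInd$ for $\RInd_Q^G$.

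We will freely use the following standard properties; see \cite[Ch.~I.3--I.6]{Jan03}, and \cite{Bru06,Zub16} for supergroups. Derived induction is transitive, commutes with inflation along the unipotent radical of $Q^+$, and is computed by sheaf cohomology on $Q^+/Q$. For a finite-dimensional $Q^+$-supermodule $M$ and a $Q$-supermodule $Y$, we have
\[
    M \otimes \RInd_Q^{Q^+} Y \cong \RInd_Q^{Q^+}(M \otimes Y),
    \qquad
    \Ext^i_{Q^+}\big(M,\RInd_Q^{Q^+} Y\big) \cong \Ext^i_Q(M,Y).
\]
All complexes below lie in the derived category and have no cohomology in negative degrees. An \emph{iterated extension} of complexes is one built from them by distinguished triangles, without shifts.

\subsection{Local computations}

Let $x=(x_1,\dotsc,x_\ell)$ be a sequence of distinct standard basis vectors, let $U$ be the span of the remaining ones, and let $P \subseteq \GL(U)$ be a parabolic subgroup. Put $V^{(s)} = U + \langle x_{s+1},\dotsc,x_\ell\rangle$. Let $Q(x,P)$ be the subgroup of $G$ preserving each $V^{(s)}$ and acting on $U$ through $P$. It acts on $V^{(s-1)}/V^{(s)}$ by a character $\eps_s$. For $\mu \in \Z^\ell$, let $\kk_\mu$ be the one-dimensional supermodule of weight $\sum_s \mu_s\eps_s$, and define
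\[
    H(x,\mu;P) := \RInd_{Q(x,P)}^G \kk_\mu.
\]

\begin{lem} \label{local}
    Suppose $1 \le s < \ell$.
    \begin{enumerate}
        \item \label{local:even} If $x_s$ and $x_{s+1}$ have the same parity and $\mu_{s+1}=\mu_s+1$, then $H(x,\mu;P)=0$.
        \item \label{local:odd} If they have opposite parities and $p \nmid \mu_s+\mu_{s+1}$, then $H(x,\mu;P) \cong H(x',\mu';P)$. Here $x'$ is obtained by interchanging $x_s$ and $x_{s+1}$, and $\mu'$ by replacing $(\mu_s,\mu_{s+1})$ with $(\mu_{s+1}+1,\mu_s-1)$.
    \end{enumerate}
    Both statements already hold after induction to any parabolic subgroup containing $Q(x,P)$ and $\GL(\langle x_s,x_{s+1}\rangle)$.
\end{lem}

\begin{proof}
    Induce first to the parabolic subgroup obtained by deleting $V^{(s)}$ from the flag. This reduces us to the case $V=\langle x_s,x_{s+1}\rangle$. Part \ref{local:even} is then the acyclicity of $\cO(-1)$ on $\PP^1$. In \ref{local:odd}, induction from either Borel subgroup of $\GL(1|1)$ is exact, and the two induced supermodules are two-dimensional with the same pair of weights. The bracket of the two odd root vectors acts on them by $\mu_s+\mu_{s+1} \ne 0$. So both are simple, and hence they are isomorphic.
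\end{proof}

\begin{lem} \label{proj}
    Let $\ell=1$ and $P=\GL(U)$. Suppose that $a$ basis vectors of $V$ have the parity of $x_1$, and $b$ have the other parity. Then $H(x,0;P) \cong \kk$ if $a>b$, and $H(x,1;P) \cong V$ if $a \ge b$.
\end{lem}

\begin{proof}
    The complex $H(x,c;P)$ is the cohomology of $\cO(c)$ on $\PP^{a-1|b}$. This sheaf has a filtration with quotients $\Lambda^j(\kk^b) \otimes \cO_{\PP^{a-1}}(c-j)$, $0 \le j \le b$. In the two cases considered, the quotients with $j>c$ are acyclic. The others contribute $H^0$ of total dimension $1$ and $a+b$, respectively, and nothing else. The canonical maps from the simple supermodules $\kk$ and $V$ are nonzero, hence isomorphisms.
\end{proof}

\subsection{Vanishing by weights}

Suppose $W$ is a member of the flag defining a parabolic subgroup $Q$. Let $Q'$ and $Q''$ be the images of $Q$ in $\GL(V/W)$ and $\GL(W)$. Let $\tau$ be the cocharacter that scales the basis vectors in $W$ and fixes the others. We refer to weights for $\tau$ as \emph{$W$-weights}. Thus $W^*$ has $W$-weight $-1$, while $V^*$ has $W$-weights $0$ and $-1$.

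\begin{lem} \label{weights}
    Let $Y$ be a finite-dimensional $Q$-supermodule.
    \begin{enumerate}
        \item \label{weights:neg} If all $W$-weights of $Y$ are negative, then $H^i(Q,Y)=0$ for all $i$.
        \item \label{weights:zero} If all $W$-weights of $Y$ are nonpositive, then $Y^Q = (Y^\tau)^{Q' \times Q''}$.
        \item \label{weights:triv} We have $H^1(Q,\kk)=0$ and $\End_Q(V)=\kk 1_V$.
    \end{enumerate}
\end{lem}

\begin{proof}
    Under conjugation, $\kk[Q]$ has nonpositive $W$-weights. So, in \ref{weights:neg}, the Hochschild complex $Y \otimes \kk[Q]^{\otimes \bullet}$ has negative $W$-weights. But $\tau$ takes values in $Q$, and so it acts trivially on the cohomology. In \ref{weights:zero}, the kernel of $Q \to Q' \times Q''$ raises $W$-weights, and so it acts trivially on $Y^\tau$.

    For \ref{weights:triv}, an extension of two trivial supermodules has only the zero weight for the diagonal torus. Hence all root subgroups act trivially on it, and so does $Q$. An endomorphism of $V$ commuting with the torus is diagonal. It is scalar if it commutes with $Q$, since $Q$ contains one of each pair of opposite root subgroups.
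\end{proof}

\section{Filtrations of tensor powers} \label{sec:filt}

In this section, we introduce a family of induced complexes and describe their tensor products with $V$ and $V^*$. From now on, we fix an integer $N \ge n$ and assume that
\begin{equation} \label{bound}
    p > 2C^2, \qquad \text{where} \quad C := \binom{\delta+2N}{N}.
\end{equation}
We will take $N=n$ for the first fundamental theorem, and $N=n+1$ for the second.

\subsection{States and orders}

A \emph{state} of rank $d$, where $0 \le d \le n$, is a pair of sequences of integers
\[
    A = (A_1 \ge \dotsb \ge A_{\delta+d} \ge 0), \qquad B = (B_1 \ge \dotsb \ge B_d \ge 0).
\]
It is \emph{strict} if both sequences are strictly decreasing. Strict states are the shifted Frobenius coordinates of hook partitions. Precisely, $\lambda$ corresponds to the state with
\[
    d = \#\{j \ge 1 : \lambda_{j+\delta} \ge j\}, \qquad A_i = \lambda_i-i+\delta, \qquad B_j = \lambda^t_j-j-\delta.
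\]
The empty partition corresponds to the \emph{empty state} $A=(\delta-1,\dotsc,0)$, $B=()$.

An \emph{up-move} on a strict state increases one entry by one or, if $d<n$, appends a zero to both sequences. A \emph{down-move} decreases one positive entry by one or, if $d \ge 1$ and both sequences end in zero, deletes these two zeros. The result of a move is a state. The strict results correspond exactly to the hook partitions obtained by adding or removing a box, respectively.

Let $v_1,\dotsc,v_m$ and $w_1,\dotsc,w_n$ be the even and odd standard basis vectors of $V$. The \emph{letters} of a state of rank $d$ are $v_1,\dotsc,v_{\delta+d}$ and $w_1,\dotsc,w_d$, with \emph{entries} $A_i$ and $B_j$. The other basis vectors span a space $U \cong \kk^{n-d|n-d}$. An \emph{order} $x$ is a shuffle of the two lists of letters. It determines a sequence $\mu$ of \emph{weights} as follows:
\begin{align*}
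    v_i &\text{ has weight } A_i+i-\delta-j, &&\text{if exactly $j$ odd letters precede it};\\
    w_j &\text{ has weight } B_j+j+\delta-i, &&\text{if exactly $i$ even letters precede it}.
\end{align*}
We define $H(A,B;x,P) := H(x,\mu;P)$.

A \emph{cell} is a pair $(v_i,w_j)$ of letters. Its \emph{hook length} and \emph{offset} are
\[
    h = A_i+B_j+1 \ge 1 \qquad \text{and} \qquad u = A_i-B_j.
\]
The cell is \emph{singular} if $p \mid h$. Two orders \emph{agree} on a cell if they put the same one of its two letters first.

\begin{lem} \label{orders}
    \begin{enumerate}
        \item \label{orders:iso} If $x$ and $x'$ agree on all singular cells, then $H(A,B;x,P) \cong H(A,B;x',P)$.
        \item \label{orders:zero} If two letters of the same parity have equal entries and are adjacent in $x$, then $H(A,B;x,P)=0$.
        \item \label{orders:pos} If the state is strict, with partition $\lambda$, then the weights are nonnegative and sum to $|\lambda|$. The letters of weight zero form a final segment of $x$.
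    \end{enumerate}
\end{lem}

\begin{proof}
    If $v_i$ and $w_j$ are adjacent, then their weights sum to the hook length, and interchanging them changes the weights as in Lemma~\ref{local}\ref{local:odd}. We can pass from $x$ to $x'$ by adjacent interchanges, each at a cell where the two orders disagree. This proves \ref{orders:iso}. Part \ref{orders:zero} is Lemma~\ref{local}\ref{local:even}.

    In \ref{orders:pos}, we have $A_i \ge \delta+d-i$, so $v_i$ has weight at least $d-j \ge 0$. If the weight is zero, then all odd letters precede $v_i$, and $A_{i'}=\delta+d-i'$ for $i' \ge i$. So all later letters have weight zero. The odd letters are treated in the same way. The sum of the weights does not depend on the order, and equals $|\lambda|$ when the even letters come first.
\end{proof}

\begin{rem}
    Adjacency is essential in \ref{orders:zero}. For example, inducing the trivial supermodule of $\GL(1|2)$ with the order $(w_1,v_1,w_2)$ gives $H^0=H^1=\kk$. The purpose of the next subsection is to prevent a singular cell from ever separating two equal entries.
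\end{rem}

\subsection{Frames}

Let $I_\circ$ be the set of the $2C^2-1$ half-integers $\theta \in \frac12+\Z$ with $|\theta-\frac12| \le C^2-1$. A \emph{frame} is a sequence $I=(I_t)_{t \ge 1}$ of nonempty sets of consecutive elements of $I_\circ$. A \emph{cut} in $I$ is a function $\theta \colon \Z \to \R$ such that $|\theta(h+1)-\theta(h)| \le 1$ for all $h$, and
\[
    \theta(h)=\tfrac12 \quad \text{for } h \le 2,
    \qquad
    \theta(tp-1)=\theta(tp)=\theta(tp+1) \in I_t \quad \text{for } t \ge 1.
\]
By \eqref{bound}, every frame has a cut. The \emph{$\theta$-order} of a state is defined by
\[
    v_i \text{ precedes } w_j \iff A_i-B_j-\theta(A_i+B_j+1) > 0.
\]
The expression on the right is weakly increasing in $A_i$ and weakly decreasing in $B_j$, so this rule does define a shuffle. It has the following properties.
\begin{enumerate}[label=(O\arabic*)]
    \item \label{O1} Consecutive letters of the same parity with equal entries are adjacent.
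    \item \label{O2} An even letter with entry $0$ follows all odd letters. An odd letter with entry $0$ follows all even letters with positive entry.
\end{enumerate}
The first is clear. The second follows from $|\theta(h)-\frac12| \le \max(h-2,0)$.

A frame $I$ \emph{fits} a state if, for all $t \ge 1$, no cell of hook length $tp$ has its offset between two elements of $I_t$. In this case, Lemma~\ref{orders}\ref{orders:iso} shows that
\[
    X(A,B;I,P) := H(A,B;x,P), \qquad \text{$x$ the $\theta$-order of a cut $\theta$ in $I$},
\]
does not depend on $\theta$, up to isomorphism. In particular, it is unchanged if we shrink the sets $I_t$. By \ref{O1}, it is zero unless the state is strict. We omit $P$ from the notation when $P=\GL(U)$.

In what follows, $\epsilon=+1$ refers to up-moves and $\epsilon=-1$ to down-moves. A frame is \emph{$\epsilon$-safe} for a state if, for all $t \ge 1$ and every cell of hook length $tp-\epsilon$, neither $u-\frac12$ nor $u+\frac12$ lies in $I_t$, where $u$ is the offset of the cell.

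\begin{lem} \label{move}
    Suppose $I$ fits the strict state $(A,B)$ and is $\epsilon$-safe for it. Let $x$ be the $\theta$-order of $(A,B)$ for a cut $\theta$ in $I$. If the state $(A',B')$ is obtained by adding $\epsilon$ to one entry, then $I$ fits $(A',B')$, and $x$ agrees with the $\theta$-order of $(A',B')$ on the singular cells of $(A',B')$. Hence
    \[
        H(A',B';x,P) \cong X(A',B';I,P).
    \]
\end{lem}

\begin{proof}
    Consider a cell of $(A',B')$ with hook length $tp$. If its entries did not change, there is nothing to prove. Otherwise, it had hook length $tp-\epsilon$ and some offset $u$, and its new offset is $u \pm 1$. By safety, $I_t$ lies entirely above $u+1$ or entirely below $u-1$. Since $\theta(tp-\epsilon)=\theta(tp) \in I_t$, the claims follow.
\end{proof}

We can make a frame safe by shrinking it, but we must ensure that it is never used up. Fix $t$ and $\epsilon$, and attach to the letters the numbers
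\[
    \rho(v_i) = 2A_i+1+\epsilon-tp, \qquad \rho(w_j) = tp-1-\epsilon-2B_j.
\]
If a cell has hook length $tp-\epsilon$, then $\rho$ equals its offset on both of its letters. We declare letters to be \emph{active} according to the following table:
\[
    \begin{array}{c|cc}
        & v_i \text{ is active if} & w_j \text{ is active if} \\ \hline
        \epsilon=+1 & \rho(v_i) < \max I_t+1 & \rho(w_j) > \min I_t-1 \\
        \epsilon=-1 & \rho(v_i) > \min I_t-1 & \rho(w_j) < \max I_t+1
    \end{array}
\]
An inactive letter stays inactive if we shrink $I_t$ or add $\epsilon$ to its entry. Let $a_t^\epsilon$ and $b_t^\epsilon$ be the numbers of active even and odd letters, each increased by $N-d$ when $\epsilon=+1$. Thus $a_t^\epsilon \le \delta+N$ and $b_t^\epsilon \le N$.

\begin{defin}
    Put $\kappa_{+1}=2C$ and $\kappa_{-1}=2$. A frame $I$ is \emph{$\epsilon$-ample} for a state if it fits the state and
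    \[
        |I_t| \ge \kappa_\epsilon \binom{a_t^\epsilon+b_t^\epsilon}{a_t^\epsilon} - 1 \qquad \text{for all } t \ge 1.
    \]
\end{defin}

\begin{lem} \label{game}
    \begin{enumerate}
        \item \label{game:start} The frame with $I_t=I_\circ$ for all $t$ is $(+1)$-ample for the empty state.
        \item \label{game:turn} A $(+1)$-ample frame is $(-1)$-ample.
        \item \label{game:shrink} An $\epsilon$-ample frame can be shrunk to one that is $\epsilon$-ample and $\epsilon$-safe.
        \item \label{game:move} If $I$ is $\epsilon$-ample and $\epsilon$-safe for a strict state, then it is $\epsilon$-ample for every state obtained by one move in the direction $\epsilon$.
    \end{enumerate}
\end{lem}

\begin{proof}
    Parts \ref{game:start} and \ref{game:turn} hold because the binomial coefficient in the definition lies between $1$ and $C$.

    For \ref{game:shrink}, suppose that a cell of hook length $tp-\epsilon$ and offset $u$ violates safety, and write $a=a_t^\epsilon$, $b=b_t^\epsilon$, $\kappa=\kappa_\epsilon$. Both letters of the cell are active. Removing $u \pm \frac12$ from $I_t$ leaves a part below $u-1$ and a part above $u+1$, of total size at least
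    \[
        |I_t|-2 \ge \kappa\binom{a+b-1}{a-1} + \kappa\binom{a+b-1}{a} - 3.
    \]
    According to the table, passing to one of the parts makes the even letter inactive, and passing to the other makes the odd letter inactive. Either the former has size at least $\kappa\binom{a+b-1}{a-1}-1$, or the latter has size at least $\kappa\binom{a+b-1}{a}-1$. We replace $I_t$ by such a part. The new frame is $\epsilon$-ample, and the cell no longer violates safety. We repeat this for the finitely many remaining cells.

    For \ref{game:move}, no move increases $a_t^\epsilon$ or $b_t^\epsilon$. Indeed, appending zeros adds at most one active letter of each parity, and lowers $N-d$ by one. It remains to see that $I$ still fits. For a change of one entry, this is Lemma~\ref{move}, and for a deletion it is clear. A singular cell created by appending zeros has $|u|=h-1 \ge p-1 > C^2$, so its offset lies outside the range of $I_\circ$.
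\end{proof}

\subsection{Adding a box}

\begin{prop} \label{up}
    Suppose $I$ is $(+1)$-ample for the strict state $(A,B)$. Then $X(A,B;I) \otimes V$ is an iterated extension of complexes $X(A',B';I')$ with $I'$ $(+1)$-ample, one for each strict state $(A',B')$ obtained by an up-move.
\end{prop}

\begin{proof}
    By Lemma~\ref{game}\ref{game:shrink}, we may assume that $I$ is $(+1)$-safe. Let $x$ be the $\theta$-order of a cut in $I$, with weights $\mu$. Then $X(A,B;I) \otimes V \cong \RInd(\kk_\mu \otimes V)$. The supermodule $V$ has a filtration, stable under $Q(x,\GL(U))$, whose quotients are $U$ and the characters $\eps_s$. The character $\eps_s$ increases the entry of $x_s$ by one. By Lemma~\ref{move}, it contributes $X(A',B';I)$ for the resulting state.

    Now suppose $U \ne 0$, so that $d<n$. By two applications of Lemma~\ref{proj}, the $\GL(U)$-supermodule $U$ is induced from the letters $(w_{d+1},v_{\delta+d+1})$ with weights $(1,0)$. Hence
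    \[
        \RInd(\kk_\mu \otimes U) \cong H(A',B';x',\GL(U')),
    \]
    where $(A',B')$ is obtained by appending zeros, $x'=(x,w_{d+1},v_{\delta+d+1})$, and $U'$ is the span of the basis vectors not in $x'$. By \ref{O2}, $x'$ agrees with the $\theta$-order of $(A',B')$, except possibly on a cell of hook length $1$. So this term is $X(A',B';I)$.

    In all cases $I$ is $(+1)$-ample for the new state, by Lemma~\ref{game}\ref{game:move}, and the terms with nonstrict states vanish.
\end{proof}

\begin{cor} \label{filtration}
    The supermodule $V^{\otimes r}$ is an iterated extension of complexes $X(A,B;I)$ with $I$ $(+1)$-ample, one for each standard tableau whose shape is a hook partition of $r$.
\end{cor}

\begin{proof}
    The empty state has $\delta$ even letters, all of weight zero. So its complex is $\kk$, by $\delta$ applications of Lemma~\ref{proj}. The result follows from Lemma~\ref{game}\ref{game:start} and Proposition~\ref{up}.
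\end{proof}

\subsection{Removing a box}

\begin{prop} \label{down}
    Suppose $I$ is $(-1)$-ample and $(-1)$-safe for the strict state $(A,B)$. Let $x$ be the $\theta$-order of a cut in $I$, with weights $\mu$, and let $W$ be the span of $U$ and the letters of weight zero. Then, for any $P$, the complex
    \[
        \RInd_{Q(x,P)}^G \big( (V/W)^* \otimes \kk_\mu \big)
    \]
    is an iterated extension of complexes $X(A',B';I,P')$ with $I$ $(-1)$-ample, one for each strict state $(A',B')$ obtained by a down-move.
\end{prop}

\begin{proof}
    By Lemma~\ref{orders}\ref{orders:pos}, $W$ belongs to the flag defining $Q(x,P)$. The supermodule $(V/W)^*$ has a filtration whose quotients are the characters $-\eps_s$, for the letters $x_s$ of positive weight. If the entry of $x_s$ is positive, then Lemma~\ref{move} shows that $-\eps_s$ contributes $X(A',B';I,P)$, where this entry has been lowered by one. Every strict state obtained by lowering an entry arises in this way, since its weights are nonnegative.

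    By \ref{O2}, a letter with entry zero has weight zero, with one exception. If $d \ge 1$ and $A_{\delta+d}=B_d=0$, then $x$ ends with $(w_d,v_{\delta+d})$, and these letters have weights $(1,0)$. Lowering the weight of $w_d$ gives $(0,0)$. We absorb both letters into $U$, replacing $P$ by the corresponding parabolic subgroup $P'$ of $\GL(U+\langle w_d,v_{\delta+d}\rangle)$. This term is $X(A',B';I,P')$, where the two zeros have been deleted. Ampleness follows from Lemma~\ref{game}\ref{game:move}.
\end{proof}

\section{Fullness} \label{sec:full}

In this section, we prove the first fundamental theorem. For a complex $X$, consider the right $\kk\fS_r$-module $E_r(X) := \Hom_G(V^{\otimes r},X)$ and the map
\[
    \gamma_r \colon E_r(X) \otimes_{\kk\fS_r} \kk\fS_{r+1} \to E_{r+1}(X \otimes V),
    \qquad g \otimes \sigma \mapsto (g \otimes 1_V) \circ \sigma.
\]
We write $Z_r(X)$ for the kernel of $\gamma_r$.

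\begin{defin}
    A complex $X$ is \emph{good} if, for all $r \ge 0$, we have $\Ext^1_G(V^{\otimes r},X)=0$ and $\gamma_r$ is surjective.
\end{defin}

\begin{lem} \label{extension}
    If $X' \to X \to X''$ is a distinguished triangle with $X'$ and $X''$ good, then $X$ is good, and the sequences
    \[
        0 \to E_r(X') \to E_r(X) \to E_r(X'') \to 0,
        \qquad
        0 \to Z_r(X') \to Z_r(X) \to Z_r(X'') \to 0
    \]
    are exact.
\end{lem}

\begin{proof}
    The vanishing of $\Ext^1$ and the first sequence come from the long exact sequence. The maps $\gamma_r$ send the induction of the first sequence to the left exact sequence
    \[
        0 \to E_{r+1}(X' \otimes V) \to E_{r+1}(X \otimes V) \to E_{r+1}(X'' \otimes V),
    \]
    and the two outer maps are surjective. Now apply the snake lemma.
\end{proof}

\begin{prop} \label{good}
    Suppose $I$ is $(-1)$-ample for a strict state $(A,B)$ with partition $\lambda$. Then, for any $P$, the complex $X=X(A,B;I,P)$ is good, and $\dim E_{|\lambda|}(X)=f^\lambda$.
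\end{prop}

\begin{proof}
    We use induction on $|\lambda|$. By Lemma~\ref{game}\ref{game:shrink}, we may assume that $I$ is $(-1)$-safe. We use the notation of Proposition~\ref{down}, and put $Q=Q(x,P)$. The scalar matrices act on $X$ with weight $|\lambda|$, so we only need to consider $r=|\lambda|$. If $r=0$, then $\mu=0$, and the claims are Lemma~\ref{weights}\ref{weights:triv}.

    Suppose $r>0$, and consider the exact sequence of $Q$-supermodules
    \[
        0 \to Y \to V^* \otimes \kk_\mu \to W^* \otimes \kk_\mu \to 0,
        \qquad \text{where} \quad Y = (V/W)^* \otimes \kk_\mu.
    \]
    By Proposition~\ref{down}, Lemma~\ref{extension}, and induction, $\RInd Y$ is good. Moreover, $\dim E_{r-1}(\RInd Y)$ is the sum of the $f^\nu$ over the partitions $\nu$ obtained by removing a box from $\lambda$, which is $f^\lambda$. The supermodule $\kk_\mu$ has $W$-weight zero, so $(V^*)^{\otimes (r-1)} \otimes W^* \otimes \kk_\mu$ has negative $W$-weights. Lemma~\ref{weights}\ref{weights:neg} therefore gives
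    \[
        \Ext^i_Q(V^{\otimes r},\kk_\mu) \cong \Ext^i_Q(V^{\otimes (r-1)},Y) \qquad \text{for all } i.
    \]
    This proves the statements about $\Ext^1$ and $\dim E_r(X)$.

    It remains to prove that $\gamma_r$ is surjective. Let $\varphi \in \Hom_Q(V^{\otimes (r+1)},\kk_\mu \otimes V)$. Dualizing the last factor of the source, we view $\varphi$ as an element of $\Hom_Q(V^{\otimes r},V^* \otimes \kk_\mu \otimes V)$. Its image $\bar\varphi$ in $\Hom_Q(V^{\otimes r},W^* \otimes \kk_\mu \otimes V)$ is an invariant of a supermodule with nonpositive $W$-weights. By Lemma~\ref{weights}\ref{weights:zero} and \ref{weights:triv},
    \[
        \bar\varphi \in \Hom_{Q'}\big((V/W)^{\otimes r},\kk_\mu\big) \otimes \End_{Q''}(W) = E_r(X) \otimes \kk 1_W.
    \]
    So, after subtracting $g \otimes 1_V$ for some $g \in E_r(X)$, we may assume that $\bar\varphi=0$. Then $\varphi$ lies in $\Hom_Q(V^{\otimes r},Y \otimes V)$. Since $\RInd Y$ is good, this space is spanned by the maps $(g' \otimes 1_V) \circ \sigma'$, with $\sigma' \in \fS_r$ and
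    \[
        g' \in \Hom_Q(V^{\otimes (r-1)},Y) \subseteq \Hom_Q(V^{\otimes (r-1)},V^* \otimes \kk_\mu) \cong E_r(X).
    \]
    Undoing the dualization turns each of these into a map $(g \otimes 1_V) \circ \sigma$ with $g \in E_r(X)$ and $\sigma \in \fS_{r+1}$, as required.
\end{proof}

\begin{theo} \label{FFT}
    Suppose $p > 2\binom{m+n}{m}^2$. Then, for all $r \ge 0$, the map $\Phi_r \colon \kk\fS_r \to \End_G(V^{\otimes r})$ is surjective, and $\Ext^1_G(V^{\otimes r},V^{\otimes r})=0$. In particular, the superfunctor
    \[
        \sG \colon \OB_\kk(m-n) \to \GL(m|n)\smod
    \]
    is full.
\end{theo}

\begin{proof}
    Take $N=n$. By Corollary~\ref{filtration}, Lemma~\ref{game}\ref{game:turn}, Proposition~\ref{good}, and Lemma~\ref{extension}, the supermodule $V^{\otimes r}$ is good. This gives the vanishing of $\Ext^1$. It also shows that $\End_G(V^{\otimes (r+1)})$ is spanned by the maps $(g \otimes 1_V) \circ \sigma$, with $g \in \End_G(V^{\otimes r})$ and $\sigma \in \fS_{r+1}$. The surjectivity of $\Phi_r$ follows by induction on $r$.
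\end{proof}

\begin{cor} \label{flat}
    Under the hypothesis of Theorem~\ref{FFT}, the morphism spaces between tensor products of copies of $V$ and $V^*$ have the same dimensions as in characteristic zero, and $\Ext^1_G$ vanishes between any two such tensor products.
\end{cor}

\begin{proof}
    By duality, each of these spaces is either zero, because of the scalar matrices, or isomorphic to $\End_G(V^{\otimes r})$ or $\Ext^1_G(V^{\otimes r},V^{\otimes r})$ for some $r$. Theorem~\ref{FFT} forces equality in \eqref{semicont}.
\end{proof}

For an algebra $R$, the category $\OB_\kk(R^{\mathrm{op}};m-n)$ of \cite[\S5]{SS23} is obtained by allowing strands to carry tokens labelled by elements of $R$. These act on $R^{m|n}$ by right multiplication.

\begin{cor} \label{forms}
    Let $R$ be a central simple $\kk$-algebra of degree $s$, and suppose $p > 2\binom{sm+sn}{sm}^2$. Then the oriented incarnation superfunctor from $\OB_\kk(R^{\mathrm{op}};m-n)$ to supermodules over the group superscheme $\GL(m|n,R)$ is full.
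\end{cor}

\begin{proof}
    Fullness can be checked over a splitting field of $R$. There the supergroup is $\GL(sm|sn)$, the supermodule $R^{m|n}$ is a sum of $s$ copies of the natural supermodule, and the tokens give all matrix units between these copies. So the result follows from Theorem~\ref{FFT}.
\end{proof}

\section{The kernel} \label{sec:kernel}

In this section, we prove the second fundamental theorem. We will identify the relations for $\GL(m|n)$ with certain spaces of invariants for $\GL(m+1|n+1)$. We begin with a generation property of these spaces.

\subsection{Cornered states}

We call a strict state \emph{cornered} if it has rank $n \ge 1$ and both of its sequences end in zero. Equivalently, the box in row $m$ and column $n$ is a removable box of its partition. The smallest cornered state corresponds to the rectangle with $m$ rows and $n$ columns.

\begin{lem} \label{corner}
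    Suppose $I$ is $(-1)$-ample for a cornered state $(A,B)$ whose partition has size $r>mn$. Then $E_r(X(A,B;I))$ is generated by a $\kk\fS_{r-1}$-submodule having a filtration with quotients $E_{r-1}(X(A',B';I'))$, where the $(A',B')$ are cornered and the $I'$ are $(-1)$-ample.
\end{lem}

\begin{proof}
    Choose $s,s' \ge 1$ maximal such that $A$ ends with $s-1,\dotsc,0$ and $B$ ends with $s'-1,\dotsc,0$. Call the corresponding letters \emph{inner}, and the others \emph{outer}. The outer even and odd letters have entries at least $s+1$ and $s'+1$, respectively. Since $r>mn$, there is at least one outer letter. Let $W$ be the span of the inner letters, and let $Q^+$ be its stabilizer.

    For any state reached from $(A,B)$ by down-moves, and any cut $\theta$, the \emph{split order} lists the outer letters first and the remaining inner letters last, each group in its $\theta$-order. The inner entries are less than $m$, and $C \ge m+n$. So a singular cell with one outer and one inner letter has
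    \[
        |u| \ge p-2m+1 > C^2,
    \]
    with $u$ positive exactly when the outer letter is even. It follows that the split order agrees with the $\theta$-order on all singular cells. In particular, $X(A,B;I) \cong \RInd_Q^G \kk_\mu$, where $Q \subseteq Q^+$ and $\mu$ are given by the split order.

    \emph{Claim.} For $a \ge 0$ and $b \in \{1,2\}$, the complex
    \[
        \RInd_Q^G \big( (W^*)^{\otimes a} \otimes ((V/W)^*)^{\otimes b} \otimes \kk_\mu \big)
    \]
    is an iterated extension of complexes $X(A',B';I',P')$ with $I'$ $(-1)$-ample, and of complexes killed by all the functors $\Ext^i_G(V^{\otimes c},-)$. If $(a,b)=(0,1)$, only terms of the first kind occur, and their states are cornered.

    Since $W^*$ and $(V/W)^*$ are $Q^+$-supermodules, we may induce to $Q^+$ first, and then tensor with one factor at a time. At each step we argue as in Proposition~\ref{down}, shrinking the frame to a safe one and using split orders in place of $\theta$-orders. Any two split orders agree on cells with one outer and one inner letter. So the reorderings provided by Lemma~\ref{move} take place among the inner letters or among the outer letters. By the last sentence of Lemma~\ref{local}, they give isomorphisms over $Q^+$. For the same reason, a term vanishes over $Q^+$ if two inner entries, or two outer entries, of the same parity become equal.

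    First tensor with the $a$ copies of $W^*$. During these steps, the outer letters keep their entries and have positive weight, and the split order satisfies \ref{O2}. Let $W_0 \subseteq W$ be the span of $U$ and the letters of weight zero at the current step. The submodule $(W/W_0)^*$ of $W^*$ contributes down-moves on the inner letters, exactly as in Proposition~\ref{down}. The quotient $W_0^*$ contributes a term with negative $W_0$-weights. These weights remain negative after tensoring with $W^*$, $(V/W)^*$, or $V^*$. By Lemma~\ref{weights}\ref{weights:neg}, this term is killed by all the $\Ext^i_G(V^{\otimes c},-)$.

    Now tensor with the $b$ copies of $(V/W)^*$. Each lowers one outer entry. After the first of these steps, the outer entries are still positive and exceed the inner entries of the same parity. After the second, they are at least as large as those inner entries, and nonnegative. So we always obtain states, and an outer entry can equal an inner one only at the very end. At that point we induce to $G$ and return to the $\theta$-order, where the nonstrict states give zero. This proves the claim.

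    By the claim and Proposition~\ref{good},
    \begin{equation} \label{H1}
        H^1\big(Q,\ (W^*)^{\otimes a} \otimes ((V/W)^*)^{\otimes 2} \otimes (V^*)^{\otimes c} \otimes \kk_\mu \big) = 0 \qquad \text{for all } a,c \ge 0.
    \end{equation}
    For $0 \le j \le r$, let $T_j = (W^*)^{\otimes j} \otimes (V^*)^{\otimes (r-j)} \otimes \kk_\mu$, a quotient of $T_0$. Then $E_r(X(A,B;I))=T_0^Q$. Let $L_j \subseteq T_0$ consist of the tensors whose $j$-th factor lies in $(V/W)^*$. We will show that $T_0^Q=\sum_j L_j^Q$.

    Since the outer letters have positive weight, $T_r^Q=0$. Suppose $\varphi \in T_0^Q$ maps to zero in $T_j$, where $j \ge 1$. Then its image in $T_{j-1}$ lies in the image of $L_j$. The kernel of $L_j \to T_{j-1}$ has a filtration whose quotients are supermodules of the form appearing in \eqref{H1}. So invariants lift, and after subtracting an element of $L_j^Q$, we may assume that $\varphi$ maps to zero in $T_{j-1}$. Descending from $j=r$ proves the assertion.

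    The spaces $L_j^Q$ are permuted transitively by $\fS_r$. Hence $T_0^Q$ is generated by
    \[
        L_r^Q \cong E_{r-1}\big( \RInd_Q^G((V/W)^* \otimes \kk_\mu) \big).
    \]
    This has the required filtration, by the case $(a,b)=(0,1)$ of the claim and Lemma~\ref{extension}.
\end{proof}

\subsection{The second fundamental theorem}

Let $\nu$ be the rectangle with $m+1$ rows and $n+1$ columns, and put $r_0=|\nu|$. Let $z \in \Q\fS_{r_0}$ be the central primitive idempotent attached to $\nu$. The denominators of $z$ divide the product of the hook lengths of $\nu$, each of which is at most $m+n+1$. So, when $p>m+n+1$, we may view $z$ as an idempotent of $\kk\fS_{r_0}$. It then generates an ideal of dimension $(f^\nu)^2$, and $\Phi_{r_0}(z)=0$.

\begin{theo} \label{SFT}
    Suppose $p > 2\binom{m+n+2}{m+1}^2$. Then $K_r=\ker\Phi_r$ is zero for $r<r_0$, and is generated by $z$ as a two-sided ideal for $r \ge r_0$. Consequently, $\sG$ induces a full and faithful superfunctor from the quotient of $\OB_\kk(m-n)$ by the tensor ideal generated by $z$.
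\end{theo}

\begin{proof}
    Take $N=n+1$, so that the preceding results apply to both $G$ and $\tilde G=\GL(m+1|n+1)$, with the same frames. Let $J_r \subseteq K_r$ be the ideal generated by $z$, with $J_r=0$ for $r<r_0$. For $r \le r_0$, we have $J_r=K_r$ by the equality in \eqref{semicont}.

    We say that a right $\kk\fS_r$-module $M$ is \emph{$z$-generated} if $M=MJ_r$. This property is preserved by quotients, extensions, and induction to $\fS_{r+1}$. It suffices to show that each $K_r$ is $z$-generated. By Theorem~\ref{FFT}, we have $E_r(V^{\otimes r})=\kk\fS_r/K_r$, and so there is an exact sequence
    \[
        0 \to K_r \otimes_{\kk\fS_r} \kk\fS_{r+1} \to K_{r+1} \to Z_r(V^{\otimes r}) \to 0.
    \]
    By Corollary~\ref{filtration} and Lemma~\ref{extension}, it is therefore enough to prove that $Z_r(X)$ is $z$-generated for $X=X(A,B;I)$, where $I$ is $(+1)$-ample and $(A,B)$ is strict, with partition $\lambda$ of size $r$.

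    By Propositions~\ref{up} and \ref{good}, the target of $\gamma_r$ has dimension $\sum f^{\lambda'}$, summed over the hook partitions $\lambda'$ obtained by adding a box to $\lambda$. Its source has dimension $(r+1)f^\lambda$, which is the same sum over \emph{all} partitions obtained by adding a box. If the rank $d$ of the state is less than $n$, then all of these are hook partitions. So $\gamma_r$ is bijective, and $Z_r(X)=0$.

    Now suppose $d=n$. We may assume that $I$ is $(+1)$-safe, and we write $X=\RInd_Q^G\kk_\mu$ using a $\theta$-order. The same state and order define a parabolic subgroup $\tilde Q$ of $\tilde G$. It preserves a subspace $U \cong \kk^{1|1}$ of the natural supermodule $\tilde V$, and $\tilde V/U=V$. By Lemma~\ref{weights}\ref{weights:zero}, we have
    \[
        \Hom_{\tilde Q}(\tilde V^{\otimes c},Y) = \Hom_Q(V^{\otimes c},Y)
    \]
    for any finite-dimensional $Q$-supermodule $Y$. We apply this with $Y=\kk_\mu$ and $Y=\kk_\mu \otimes V$. It shows that the map $\gamma_r$ for $G$ is the map $\gamma_r$ for $\tilde G$, followed by the map induced by $\tilde V \to V$. The map $\gamma_r$ for $\tilde G$ is bijective by the previous paragraph, since $d<n+1$. Therefore
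    \begin{equation} \label{relations}
        Z_r(X) \cong \Hom_{\tilde Q}(\tilde V^{\otimes (r+1)},\kk_\mu \otimes U) \cong E_{r+1}\big(X(A',B';I)\big).
    \end{equation}
    The last term is formed for $\tilde G$, and $(A',B')$ is obtained by appending zeros, as in the proof of Proposition~\ref{up}. This term vanishes unless $(A',B')$ is strict, in which case it is a cornered state for $\tilde G$ and $I$ is $(-1)$-ample for it.

    By Lemma~\ref{corner} for $\tilde G$, and induction on the size of the partition, it remains to treat the cornered state of $\nu$ itself. This state has no singular cells, so the frame plays no role. By \eqref{relations}, the module in question is $Z_{r_0-1}(X)$, where $X$ corresponds to $\nu$ with its corner box removed. That is a hook partition for $G$, so $X$ occurs in $V^{\otimes (r_0-1)}$ by Corollary~\ref{filtration}. Thus the module is a subquotient of $K_{r_0}=z\,\kk\fS_{r_0}$, on which $z$ acts as the identity. Hence it is $z$-generated.

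    The final assertion of the theorem follows from Theorem~\ref{FFT} and the reduction in Section~\ref{sec:inc}.
\end{proof}

\end{document}
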